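\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathcal K}
\begin{document}
\title{Fibred surfaces whose diffeomorphism type depends only on the Chern numbers.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

By Freedman's theorem \cite{Fr}, a simply connected algebraic surface is determined up to oriented homeomorphism by $K^2$, $\chi=\chi(\mathcal O)$ and the parity of its intersection form. For minimal surfaces of general type, Seiberg--Witten theory supplies one further differentiable invariant, the divisibility of $K$ \cite{FM}. Whether these data determine the diffeomorphism type is not known.

The oldest test case is due to Horikawa \cite{Ho}, who found two deformation types of homeomorphic surfaces with $K^2=2p_g-4$ whenever $16\mid K^2$. Catanese and Manfredini \cite{CM} computed orbifold fundamental groups of very singular models of these surfaces, with a view to their Donaldson invariants. Akhmedov and Katzarkov \cite{AK} have now shown that the two types are diffeomorphic, and with Auroux \cite{AAK} that they are symplectomorphic. Other diffeomorphisms between simply connected surfaces had been found by Catanese and Wajnryb \cite{CW}. The closest general result is Auroux's \cite{Au}: two Lefschetz fibrations with sections, of the same genus and with the same numerical invariants, become isomorphic after sufficiently many fibre sums with a universal fibration.

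In all these works the two manifolds carry fibrations of the \emph{same genus}. This leaves open whether the smooth structure remembers, even roughly, the genus of the curves which sweep out the surface. We show that in a stable range it does not, and we obtain there a classification by the Chern numbers alone.

Homeomorphisms and diffeomorphisms will preserve orientations. The \emph{type} of a closed $4$-manifold is $\tau(X)=((e+\sigma)/4,\,2e+3\sigma)$, which we also write $(\chi,K^2)$. Unless another base is named, a \emph{Lefschetz fibration} is a nontrivial one over $S^2$, of genus $g\ge2$, whose vanishing cycles are nonseparating. Its \emph{slope} is $(K^2+8g-8)/(\chi+g-1)$; the denominator is positive \cite{Sm}. We call it \emph{full} if its monodromy group is the whole mapping class group. The total space is then simply connected and not spin.

A \emph{bifibred surface} is a smooth projective surface $Z$ with a finite morphism $(f,h):Z\to\PP^1\times\PP^1$ of degree $d\ge2$, ramified with index $2$ along each component of the ramification curve, such that $f$ and $h$ have connected fibres $F$, $G$ and only nondegenerate critical points. Let $Z(a,b)$ be its pull-back by a general pair of maps $\alpha,\beta:\PP^1\to\PP^1$ of degrees $a,b$. If $\sigma(Z)<0$ we put
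$$s(Z)=\frac{8D^2}{D^2-\sigma(Z)},\qquad D=K_Z+2F+2G,$$
and we shall see that $4\le s(Z)<8$. Our main result is the following.

\begin{theorem}
Fix $s$ with $5\le s<8$. There are an integer $g_0$, a point $\tau_0\in\ZZ^2$, a closed convex cone $\KK\subset\mathbb R^2$ whose interior contains $\{2\chi<K^2\le s\chi\}$, and for each lattice point $\tau\in\tau_0+\KK$ a smooth $4$-manifold $M(\tau)$ of type $\tau$, with these properties.
\begin{itemize}
\item[(a)] Let $Z$ be bifibred, with $\sigma(Z)<0$ and $s(Z)\le s$. There is an $N$ such that, if $a,b\ge N$ and $f$ is full on $X=Z(a,b)$, then $X$ is diffeomorphic to $M(\tau(X))$.
\item[(b)] Let $\mathcal L$ be a finite set of Lefschetz fibrations, of arbitrary genera $\ge g_0$ and slopes in $(2,s]$. There is an $N$ such that every fibre sum $X$ of members of $\mathcal L$, with arbitrary gluings and at least $N$ full summands, is diffeomorphic to $M(\tau(X))$.
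\item[(c)] For some constant $c>0$, $M(\tau)$ carries a full Lefschetz fibration of every genus $g$ with $g_0\le g\le c\cdot\mathrm{dist}(\tau-\tau_0,\partial\KK)$.
\end{itemize}
\end{theorem}

\begin{corollary}
Let $Z,Z'$ be bifibred surfaces of negative signature. If $a,b,a',b'$ are large and $f$ is full on $Z(a,b)$ and on $Z'(a',b')$, then these two surfaces are diffeomorphic if and only if they are homeomorphic.
\end{corollary}

No stabilization is performed here, and the genera of the fibres are unbounded and unrelated. Part (a) applies for instance to the smooth surfaces of tridegree $(d,a,b)$ in $(\PP^1)^3$, for fixed $d\ge3$ and $\gcd(d-2,b-2)=1$. By (c), these admit smooth Lefschetz fibrations whose genus is independent of $a$ and $b$. The loss of the genus can also be seen within algebraic geometry.

\begin{corollary}
Let $X_n\subset(\PP^1)^3$ be a smooth surface of tridegree $(3,n,n)$. It is not covered by curves of geometric genus less than $n/2$. Nevertheless, for each sufficiently large even $g$ and all $n\ge n(g)$, it is diffeomorphic to a minimal surface of general type with a holomorphic fibration of genus $g$ over $\PP^1$.
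\end{corollary}

The constants are not made explicit. We do not treat small genus (so the theorem is independent of \cite{AK}), divisible canonical classes, or the symplectic structures.

Here is the idea of the proof. Following \cite{Au}, one may use $k$ negative Dehn twists at a time while transforming a monodromy factorization, provided $k$ full summands are held in reserve. The first point is that a bounded $k$ suffices to take the monodromy of $Z(a,b)$ completely apart, because it consists of a bounded number of layers of local twists on a long fibre. The second point is that its type can then be stored in a subsurface of bounded genus, as a long positive factorization of a fixed mapping class. The third point is that this store can be placed in the Milnor fibre of a singular point of a surface with two fibrations. It is then visible from both, and can be filled through one and emptied through the other. This changes the genus.

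Section two describes the surfaces we use. Section three proves the theorem in five steps. Section four contains the numerical calculations and the proof of Corollary 2.

\section{Chains and trigonal surfaces.}

Let $S$ be a compact connected oriented surface and $\Gamma(S)$ its mapping class group rel boundary; we use standard facts from \cite{FaM}. A \emph{letter} is the isotopy class of a nonseparating simple closed curve $c$, and also stands for the right twist along it. A word $v$ in the letters and their inverses has a product $[v]\in\Gamma(S)$, and is a \emph{relator} if $[v]=1$. For $\varphi\in\Gamma(S)$, the conjugate $\varphi(v)$ is obtained by applying $\varphi$ to each letter. We write $\sim$ for the equivalence of positive words generated by the Hurwitz moves $cc'\leftrightarrow c(c')\,c$.

Lefschetz fibrations correspond to positive relators on a closed surface, up to $\sim$ and conjugation, and fibre sums correspond to products of conjugates \cite[Ch.~8]{GS}. This class, the \emph{monodromy}, is constant in connected families.

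\begin{lemma}\label{base}
For $b$ large, $f$ is a Lefschetz fibration on $Z(1,b)$, of genus growing linearly with $b$. If $w_b$ is its monodromy, that of $f$ on $Z(a,b)$ is $w_b^a$.
\end{lemma}

\begin{proof}
The critical points of $f$ on $Z(1,b)$ lie over those on $Z$, or over the simple tangencies of a fibre of $f$ with a fibre of $h$ above a branch value of $\beta$. Both kinds are nondegenerate. For the first kind, each component of the fibre in $Z$ has irreducible preimage and each node has $b\ge2$ preimages, so no node separates. For the second kind the fibre is irreducible, since the monodromy of $\beta$ around its other branch values is still transitive. Finally $2g-2=b(2g(F)-2+2d)-2d$, and base change by $\alpha$ is an $a$-fold fibre sum.
\end{proof}

Let $G',G''$ be two general fibres of $h$ on $Z$. Form a chain $Z_1\cup\dots\cup Z_b$, glued alternately along $G'$ and $G''$. Here $Z_2,\dots,Z_b$ are copies of $Z$, and $Z_1$ is a fixed bifibred surface having $G'$ as a general fibre of $h$, with the same restriction of $f$. The chain maps by $f$ to $\PP^1$ and by $h$ to a chain of lines.

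By a \emph{smoothed chain} we mean the member, for small $t>0$, of a flat deformation to which $f$ extends, lying over the deformation $y_1y_2=t$ of all nodes of the chain of lines. The local coordinates $y_1,y_2$ are fixed once and for all. Letting $\beta$ degenerate to a chain of maps of degree one, we see that $Z(1,b)$ deforms to a smoothed chain with $Z_1=Z$.

\begin{lemma}\label{chain}
On a smoothed chain, the fibre of $f$ is a chain $Q_1\cup\dots\cup Q_b$ of connected surfaces, consecutive ones sharing $d$ circles. The monodromy is $L_1\cdots L_\nu$, where $\nu$ is independent of $b$ and each $L_i$ is a product of disjoint twists. Each curve lies in some $Q_p\cup Q_{p+1}$, with boundedly many for each $p$.

Away from the ends, this system of curves is independent of $b$ and invariant under the shift $p\mapsto p+2$. Near the ends it depends only on the parity of $b$.
\end{lemma}

\begin{proof}
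The critical values of $f$ on $Z_1,Z,G',G''$ form a finite set independent of $b$. Fix small discs around them, and disjoint paths joining the discs to a base point. Outside the discs, the fibres for $t=0$ are chains of smooth curves. The fibres for small $t>0$ are obtained by replacing the nodes by circles, glued by the rule $\arg y_1+\arg y_2=0$. So transport along the paths preserves the pieces, and on $Q_p\cup Q_{p+1}$ it is determined by $Z_p\cup Z_{p+1}$.

Over the discs, a critical point of $f$ on $Z_p$ gives one vanishing cycle in $Q_p$. Near a critical point of $f$ on $Z_p\cap Z_{p+1}$, the Morse lemma with parameters gives
$$f=\mathrm{const}+\zeta^2+k_1y_1+k_2y_2+\text{higher terms},\qquad y_1y_2=t,$$
with fixed $k_1,k_2\ne0$. This has two nondegenerate critical points. Their vanishing cycles lie in $Q_p\cup Q_{p+1}$ and are determined, up to Hurwitz moves, by the local model. Distinct points of a fibre contribute disjoint cycles, so each disc accounts for at most two of the $L_i$.
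\end{proof}

For $\varepsilon\in\{0,1\}$ let $A(a,b,\varepsilon)\subset\PP^1\times\mathbb F_\varepsilon$ be a general surface with equation
\begin{equation}\label{eq}
\sum_{i=0}^3z^iP_i(x,y)=0,\qquad\deg_xP_i\le a,\quad\deg_yP_i\le b+\varepsilon i .
\end{equation}
The maps $f=x$ and $h=y$ have fibres of genus $2b+3\varepsilon-2$ and $2a-2$. For $a,b\ge3$ both are Lefschetz fibrations. The surfaces $Y_\varepsilon=A(1,1,\varepsilon)$ are bifibred, with $s(Y_\varepsilon)=5$ (section four).

Let $u_{b,\varepsilon}$ be the monodromy of $f$ for $a=1$, that is, of a general pencil on $\mathbb F_\varepsilon$. Let $v_{a,\varepsilon}$ be the monodromy of $h$ on $Y_\varepsilon(a,1)$. Degenerate the $y$-line to a chain of $b$ lines, giving $P_i$ degree $1+\varepsilon i$ on the first and degree $1$ on the others. These line bundles have $H^1=0$, so all their sections extend. Hence $u_{b,\varepsilon}$ is the monodromy of a smoothed chain with $Z_1=Y_\varepsilon$ and $Z=Y_0$.

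Cr\'etois and Lang \cite{CL} proved that a general pencil in an ample linear system $|L|$ on a smooth toric surface is full if $K+L$ is big and primitive. So $u_{b,\varepsilon}$ is full for $b\ge3$, as are the examples of tridegree $(d,a,b)$ mentioned above. A full relator is Hurwitz equivalent to all its conjugates (Lemma \ref{reserve}). Base change and the same degeneration thus show that the monodromies of $f$ and $h$ on $A(a,b,\varepsilon)$ are
$$u_{b,\varepsilon}^{\,a}\qquad\text{and}\qquad v_{a,\varepsilon}\,u_{a,0}^{\,b-1}.$$

\begin{lemma}\label{milnor}
Let $m\ge4$ be even, $m_0=m+3$ and $a,b\ge m_0$. Let $C=(c_1\cdots c_{m-1})^m$, where the $c_i$ form a chain of curves. Then $A(a,b,\varepsilon)$ can be chosen to contain compact domains $\Omega_f,\Omega_h$ with the following properties.
\begin{itemize}
\item[(i)] $f|\Omega_f$ and $h|\Omega_h$ are Lefschetz fibrations over a disc, with bordered fibre and monodromy $C$. An ambient isotopy carries $\Omega_f$ to $\Omega_h$, matching the fibrations on the boundaries and the two Hurwitz classes.
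\item[(ii)] The monodromies of $f$ and $h$ on the whole surface are
$$C\,B\,u_{b,\varepsilon}^{\,a-m_0}\qquad\text{and}\qquad C\,B'\,u_{a,0}^{\,b-m_0},$$
where $C$ comes from the domain, $CB\sim u_{b,\varepsilon}^{\,m_0}$, and $CB'$ is equivalent to a conjugate of $v_{a,\varepsilon}u_{a,0}^{\,m_0-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Give $x,y,z$ the weights $1,1,m/2$. Consider the affine space of polynomials (\ref{eq}) equal to $z^2-x^m-y^m$ plus terms of higher weight. Let $\mathcal A_{a,b}$ be the Zariski open subset where, away from the origin, the surface is smooth, and $f$ and $h$ have only nondegenerate critical points, with nonzero values. It is nonempty by Bertini's theorem: the terms of higher weight generate $2$-jets off the line $x=y=0$, and on this line the remaining root $z$ is simple. So $\mathcal A_{a,b}$ is connected. We take a small general smoothing of one of its members.

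Near the origin the surface is a double cover $\Omega$ of a small ball in the $(x,y)$-plane, branched along a smoothing of an ordinary $m$-fold point. Let $\ell$ be a linear form whose kernel is none of the $m$ tangents, and put $\Omega_\ell=\Omega\cap\{|\ell|\le r\}$. Here $r$ is small compared with the ball, and the smoothing is small compared with $r$. With finitely many exceptions up to scale, $\ell$ is a Lefschetz fibration on $\Omega_\ell$. A general path of forms from $x$ to $y$, chosen before $r$, gives the isotopy. The fibration $x$ is equivalent to the pull-back, by a map of degree $m$, of a Morsification of $z^2-y^m$. So its monodromy is $C$, which proves (i).

Statement (ii) is preserved along paths in $\mathcal A_{a,b}$, so we may check its two halves on different members. For the first, take $P\in\mathcal A_{m_0,b}$ and a general polynomial $R$, and consider members close to
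$$P\cdot\prod_{i=1}^{a-m_0}(1-x/x_i)+t\,x^{m+1}R .$$
As $t\to0$, a general pencil splits off at each $x_i$ as a fibre summand, and the fibration defined by $P$ remains. For the second half, do the same with $y$ and $\mathcal A_{a,m_0}$.
\end{proof}

\section{Monodromy factorizations.}

A relator $r$ on a closed surface defines an achiral Lefschetz fibration. Let $\sigma$ be its signature and $n$ the exponent sum of $r$, and put
$$\tau(r)=((n+\sigma)/4,\,2n+3\sigma).$$
This is additive, and invariant under conjugation, Hurwitz moves and cancellation \cite{EN}. For a relator on a bordered surface we embed the surface in a closed one. If $r$ is positive of genus $g$, with total space $X$, then $\tau(X)=\tau(r)-(g-1)(1,8)$.

The type is integral for positive relators, because $X$ is almost complex. It is therefore always integral, since each negative letter can be cancelled by inserting a positive relator.

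In section four we exhibit relators $\kappa,\lambda$ of types $(1,2)$ and $(0,1)$ on a surface of genus $3$ with one boundary component. For $\xi\in\ZZ^2$ let $\langle\xi\rangle$ be the word $\kappa^i\lambda^j$ of type $\xi$.

\medskip\noindent{\bf Step 1. Negative letters.}

The \emph{elementary moves} are the Hurwitz moves on two adjacent positive letters, and the insertion or deletion of $cc^{-1}$ or $c^{-1}c$. Write $v\sim_kv'$ if $v$ and $v'$ are joined by elementary moves through words with at most $k$ negative letters. For words depending on parameters, write $v\approx v'$ if $v\sim_kv'$ with $k$ independent of the parameters. Since $\sim_k$ is transitive, \emph{the number of moves is irrelevant.}

The transformations
\begin{equation}\label{swap}
vw\ \longleftrightarrow\ [v](w)\,v\ \longleftrightarrow\ w\,[w]^{-1}(v)
\end{equation}
need at most two extra negative letters, and none for positive words. It suffices to check this on pairs of letters. For instance, with $c''=c(c')$,
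$$cc'^{-1}\to c''^{-1}c''cc'^{-1}\to c''^{-1}cc'c'^{-1}\to c''^{-1}c .$$
Hence a relator $r$ commutes with every word. Also $r\to rcc^{-1}\to crc^{-1}\to c(r)$. In genus $\ge2$ the letters generate $\Gamma(S)$, so $r$ can be changed into any conjugate $\varphi(r)$ with at most three extra negative letters. In particular, the position of the subsurface carrying $\langle\xi\rangle$ does not matter.

The next lemma is the argument of \cite{Au}, with a count of the summands used.

\begin{lemma}\label{reserve}
Let $u,u'$ be full positive relators on a closed surface. Then $u\sim\varphi(u)$ for all $\varphi$. If $V,V'$ are positive words with $V\sim_ku'^ky$ and $V'\sim_ku^ky$ for some word $y$, then $u^kV\sim u'^kV'$.
\end{lemma}

\begin{proof}
If $cv$ is a positive relator, (\ref{swap}) gives $cv\sim vc$ and $cv\sim c(vc)$. So $u\sim c(u)$ for every letter $c$ of $u$, and the first assertion follows. Hence for every letter $c$ there is a positive word $\bar c$ with $c\bar c\sim\bar cc\sim u$.

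For a word $v$ with $j\le k$ negative letters, obtain $R(v)$ from $u^{k-j}v$ by replacing each $c^{-1}$ by $\bar c$. Since $u$ commutes with everything, elementary moves do not change the Hurwitz class of $R(v)$. Define $\tilde c$ and $R'$ in the same way from $u'$. Then
$$u^kV\sim u'^kR(y),\qquad u'^kV'\sim u^kR'(y).$$
The right-hand sides are equivalent, because $u'\bar c\sim\bar cc\tilde c\sim u\tilde c$.
\end{proof}

The following is a form of Gervais's presentation \cite{Ge}.

\begin{lemma}\label{coin}
If $S$ has genus $\ge4$, every relator $r$ on $S$ is joined to $\langle\tau(r)\rangle$ by elementary moves in $S$.
\end{lemma}

\begin{proof}
Let $E$ be the group of words modulo elementary moves, and $N$ the kernel of $E\to\Gamma(S)$. Then $N$ is central, and the exponent sum identifies $E/[E,E]$ with $\ZZ$. We have $H_1(\Gamma(S))=0$ and $H_2(\Gamma(S))=\ZZ$ \cite{KS}. So $[E,E]$ is a perfect central extension of $\Gamma(S)$, and $N\cap[E,E]$ is cyclic. It contains $\kappa\lambda^{10}$, whose signature is $4$, so the signature is injective on it. Hence $\tau$ is injective on $N$.
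\end{proof}

\noindent{\bf Step 2. Storing a type in bounded genus.}

Consider a Lefschetz pencil with irreducible fibres and at least two base points. Its monodromy gives a positive word $w$ with $[w]=\delta\delta'$, on a surface $S'$ with two boundary curves $\delta,\delta'$. In section four we find two pencils for which $w\delta^{-1}\delta'^{-1}$ has type $z_1=(1,2)$, respectively a type $z_2$ of slope greater than $s$. Let $\KK$ be the cone spanned by $z_1$ and $z_2$. Let $S_0$ be a surface of genus $\gamma\ge4$ with one boundary component, in which each of the two surfaces $S'$ embeds with connected complement.

The commutator identity below goes back to \cite{BKM}, and was used in \cite{BMV} to produce arbitrarily long positive factorizations. We need to control the type, and to lengthen the factorization at bounded cost.

\begin{lemma}\label{store}
There are positive words $\Psi[\xi]$ on $S_0$, for $\xi\in\KK\cap\ZZ^2$, all with the same product, such that
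$$\Psi[\xi]\,\langle\xi'-\xi\rangle\approx\Psi[\xi']$$
whenever $|\xi'-\xi|$ is bounded.
\end{lemma}

\begin{proof}
Take one of the two words $w$, with corresponding type $z$, and write $w=Tcc'$. Neither $\delta\cup c$ nor $c'\cup\delta'$ separates $S_0$. So there is $\varphi\in\Gamma(S_0)$ with $\varphi(\delta)=c'$ and $\varphi(c)=\delta'$. The boundary twist of $S_0$ has a positive factorization containing any given letter. Multiplying by a power of it, we may assume $\varphi=[\Phi]$ with $\Phi$ positive.

Put $\psi=c\delta^{-1}$. Then
$$\varphi\psi\varphi^{-1}\psi^{-1}=\delta'c'^{-1}\delta c^{-1}=[T],$$
so $r=\Phi^{-1}T\,\psi(\Phi)$ is a relator. Modulo elementary moves,
$$\Phi r\Phi^{-1}=Tc\delta^{-1}\,\Phi\delta c^{-1}\Phi^{-1}=Tc\delta^{-1}c'\delta'^{-1}=w\delta^{-1}\delta'^{-1},$$
so $\tau(r)=z$. Define the positive words
$$\Phi[n]=T\,\psi(T)\cdots\psi^{n-1}(T)\,\psi^n(\Phi).$$
By Lemma \ref{coin} and Step 1, uniformly in $n$,
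$$\Phi[n]\langle z\rangle\approx\Phi[n]\,r\approx\Phi[n]\,\psi^n(r)\approx\Phi[n+1].$$
This gives families $\Phi_1[n]$ and $\Phi_2[n]$ for $z_1$ and $z_2$.

Each $\xi$ is uniquely $\xi_0+n_1z_1+n_2z_2$, with $n_i\ge0$ and $\xi_0$ in the half-open parallelogram spanned by $z_1,z_2$. By (\ref{swap}), each of the finitely many words $\langle\xi_0\rangle$ can be brought to the form $U^{-1}U'$ with $U,U'$ positive. Let $\Phi_0$ be the product of all these $U$, and obtain $\Phi_0[\xi_0]$ by replacing the relevant $U$ by $U'$. Then $\Phi_0\langle\xi_0\rangle\approx\Phi_0[\xi_0]$. We take $\Psi[\xi]=\Phi_0[\xi_0]\,\Phi_1[n_1]\,\Phi_2[n_2]$.
\end{proof}

Put $\Pi(\xi)=\Psi[0]^{-1}\Psi[\xi]$. This is a relator of type $\xi$ with a \emph{fixed} number of negative letters. Up to $\approx$ it is well defined on every closed surface of genus $\ge\gamma$. Moreover
\begin{equation}\label{add}
\Pi(\xi)\,\Pi(\xi')\approx\Pi(\xi+\xi')
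\end{equation}
uniformly for all $\xi,\xi'\in\KK\cap\ZZ^2$. Indeed, Lemma \ref{store} lets us transfer the summands $z_1$, $z_2$, $\xi_0$ of $\xi'$ from the second factor to the first, one at a time.

\medskip\noindent{\bf Step 3. Taking a monodromy apart.}

Call a family of relators, on closed surfaces of varying genus $\ge\gamma$, \emph{tame} if its members satisfy $\tau(r)\in\KK$ and $r\approx\Pi(\tau(r))$ uniformly. By Lemma \ref{coin}, a finite family with types in $\KK$ is tame. By (\ref{add}), all products of conjugates of members of a tame family, and of words $\Pi(\xi)$, again form a tame family.

For a bifibred surface with $\sigma(Z)<0$ we have $\tau(w_b)=b\rho+O(1)$, where $\rho$ has positive coordinates and slope $s(Z)$ (section four). If $s(Z)\le s$, then $\rho$ is interior to $\KK$. The way of cutting a word used below is borrowed from the theory of finite depth circuits (cf.\ \cite{GNVW}).

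\begin{lemma}\label{tame}
Let $\sigma(Z)<0$ and $s(Z)\le s$. For $a,b$ large, the relators $w_b$, $u_{b,\varepsilon}$ and $v_{a,\varepsilon}$ form a tame family.
\end{lemma}

\begin{proof}
All are monodromies of smoothed chains (for $v_{a,\varepsilon}$, exchange $f$ and $h$). So let $w=L_1\cdots L_\nu$ be as in Lemma \ref{chain}. We may assume $\nu\ge5$. A \emph{window} is a union of consecutive $Q_p$. We only use windows whose complementary components have large genus; their mapping class groups embed in that of the fibre.

Give each letter a position $p$ such that it lies in $Q_p\cup Q_{p+1}$, compatibly with the shift. Let $I_j$ be the subword formed by the letters of $L_i$ with $p\le j-i$, for $i=1,\dots,\nu$. Let $J_j$ be the complementary subword. A letter of $J_j$ which precedes a letter of $I_j$ is disjoint from it. So $w\sim I_jJ_j$, and likewise $J_j\sim D_jJ_{j+2}$, where $D_j$ consists of the letters between the two cuts.

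Let $j$ be far from both ends. The class $[I_j]=[J_j]^{-1}$ has a representative supported in $\bigcup_{p\le j}Q_p$, and another supported in $\bigcup_{p>j-\nu}Q_p$. It therefore preserves the window $M_j=Q_{j-\nu+1}\cup\dots\cup Q_j$ and fixes every curve outside it. On the complementary components it is thus a product of boundary twists, so $[I_j]\in\Gamma(M_j)$.

An element of $\Gamma(M_j)$ is determined by its action on the curves of a slightly larger window. As there are only $\nu$ layers, the action of $I_j$ on these curves involves only letters within a bounded distance of $j$. Hence $[I_j]$ is independent of $b$, and the shift carries it to $[I_{j+2}]$. Choose words $\ell_j$ on $M_j$ representing these classes, also invariant under the shift.

Fix a large $j_0$, and let $j$ run through $j_0,j_0+2,\dots,j_1$, where $b-j_1$ is $j_0$ or $j_0+1$. Then
$$w\approx r'\,\ell_{j_0}J_{j_0},\qquad \ell_jJ_j\approx r_j\,\ell_{j+2}J_{j+2},$$
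where $r'=I_{j_0}\ell_{j_0}^{-1}$ and $r_j=\ell_jD_j\ell_{j+2}^{-1}$. Put $r''=\ell_{j_1}J_{j_1}$. The words $r',r_j,r''$ are relators on windows of bounded size. The $r_j$ are translates of one word, and there are finitely many possibilities for $r'$ and $r''$. So Lemma \ref{coin} applies to all of them with one bound.

The word $r_j$ does not depend on $Z_1$, and comparing growth in $b$ gives $\tau(r_j)=2\rho$. Increasing $j_0$ by $2$ adds $2\rho$ to $\tau(r')$, so we may assume $\tau(r')\in\KK$. Also $\tau(w)\in\KK$ for large $b$. Put $\xi_j=\tau(r')+(j-j_0)\rho$. Lemma \ref{store} now gives, with one bound throughout,
$$w\approx\Pi(\xi_{j_0})\,\ell_{j_0}J_{j_0}\approx\Pi(\xi_{j_0+2})\,\ell_{j_0+2}J_{j_0+2}\approx\dots\approx\Pi(\xi_{j_1})\,r''\approx\Pi(\tau(w)).\qedhere$$
\end{proof}

\begin{lemma}\label{compare}
For each tame family there is a $k$ with the following property. Let $u,u',V,V'$ be positive relators on the same surface, which are products of conjugates of members of the family, with $u,u'$ full. Put $W=u^kV$ and $W'=u'^kV'$. If
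$$\tau(W)=\tau(W')\quad\text{and}\quad\eta=\tau(W)-k\tau(u)-k\tau(u')\in\KK,$$
then $W\sim W'$.
\end{lemma}

\begin{proof}
We have $V\approx\Pi(\eta+k\tau(u'))\approx u'^k\Pi(\eta)$, and similarly $V'\approx u^k\Pi(\eta)$. The bound on the negative letters depends only on the family, and not on $k$. Take $k$ to be this bound and apply Lemma \ref{reserve}.
\end{proof}

\noindent{\bf Step 4. Changing the genus.}

Identify $S_0$ with a neighbourhood of a chain $c_1,\dots,c_{2\gamma}$. The word $\Delta=(c_1\cdots c_{2\gamma})^{4\gamma+2}$ represents the boundary twist. Modulo elementary moves it is therefore central, and equal to all its conjugates.

Write $\Psi[0]=e_1\cdots e_l$, and choose conjugates $e_i\Delta_i$ of $\Delta$ beginning with the letters $e_i$. With $\Psi'=\Delta_l\cdots\Delta_1$, the word $\Psi[0]\Psi'$ equals $\Delta^l$ modulo elementary moves. So
\begin{equation}\label{subst}
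\Psi[\xi]\,\Psi'\approx\Pi(\xi)\,\Delta^l .
\end{equation}

Apply Lemma \ref{milnor} with $m=(4\gamma+2)l$. Moving the letters $c_i$ with $i>2\gamma$ to the right, we get $C\sim\Delta^lC'$. Remove $\Omega_f$ from $A(a,b,\varepsilon)$, and glue in the Lefschetz fibration over the disc with monodromy $\Psi[\xi]\Psi'C'$, which has the same boundary. Call the result $A(a,b,\varepsilon)[\xi]$. Its type is $\tau(A(a,b,\varepsilon))+\xi$.

By Lemma \ref{milnor}(i), the same manifold is obtained by making this substitution in $\Omega_h$. \emph{It therefore has two Lefschetz fibrations}, of genera $2b+3\varepsilon-2$ and $2a-2$. By Lemma \ref{milnor}(ii) and (\ref{subst}), their monodromies are
\begin{align*}
f:&\quad u_{b,\varepsilon}^{\,a-m_0}\,V_f,&V_f&\approx\Pi(\xi)\,u_{b,\varepsilon}^{\,m_0},\\
h:&\quad u_{a,0}^{\,b-m_0}\,V_h,&V_h&\approx\Pi(\xi)\,v_{a,\varepsilon}\,u_{a,0}^{\,m_0-1}.
\end{align*}
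By Lemma \ref{tame}, all the words $u_{b,\varepsilon},v_{a,\varepsilon},V_f,V_h$ with $a,b$ large form a tame family $\mathcal F_0$. Let $k_0$ be its constant in Lemma \ref{compare}. Fix $n_0\ge m_0+2k_0$ large enough that $\mathcal F_0$ covers all $a,b\ge n_0$, and define
$$\tau_0=\tau(A(n_0,n_0,0)),\qquad M(\tau)=A(n_0,n_0,0)[\tau-\tau_0],\qquad g_0=2n_0+3 .$$

\begin{lemma}\label{bridge}
For $a,b>n_0$ and $\xi\in\KK\cap\ZZ^2$, the manifold $X=A(a,b,\varepsilon)[\xi]$ is diffeomorphic to $M(\tau(X))$.
\end{lemma}

\begin{proof}
The following vectors lie in $\KK$:
$$\xi'=\xi+\tau(v_{a,\varepsilon})+(b-1-n_0)\,\tau(u_{a,0}),\qquad\xi''=\xi'+(a-n_0)\,\tau(u_{n_0,0}).$$
The fibrations $h$ on $X$ and on $A(a,n_0,0)[\xi']$ have the same genus and type. Each monodromy is $u_{a,0}^{2k_0}$ times a product of members of $\mathcal F_0$. So they are isomorphic, by Lemma \ref{compare} with $u=u'=u_{a,0}$. In the same way, the fibrations $f$ on $A(a,n_0,0)[\xi']$ and on $A(n_0,n_0,0)[\xi'']$ are isomorphic.
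\end{proof}

\noindent{\bf Step 5. Proof of the theorem.}

Every $g\ge g_0$ can be written as $2b'+3\varepsilon-2$ with $b'>n_0$. Put $u'=u_{b',\varepsilon}$, and note that $\tau(u')=O(g)$.

The type of $A(n_0+1,b',\varepsilon)$ is $\tau_0+O(g)$. Under the hypothesis of (c), with $c$ small, it differs from $\tau$ by a vector $\xi\in\KK$. So (c) follows from Lemma \ref{bridge}.

For (a) and (b), enlarge $\mathcal F_0$ by the relators $w_b$ with $b$ large, respectively by the monodromies of the members of $\mathcal L$. The family is still tame. Let $k$ be its constant in Lemma \ref{compare}, and put $a'=\max(n_0+1,\,m_0+k)$. Let $W$ be the monodromy of $X$ and $g$ its genus. For $N$ large, the following hold.
\begin{itemize}
\item We have $g\ge g_0$ and $W\sim u^kV$, with $u$ full and $u,V$ as in Lemma \ref{compare}. In case (a) take $u=w_b$. In case (b) some full member of $\mathcal L$ occurs $k$ times, and its conjugates are all equivalent.
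\item The distance from $\tau(W)\in\KK$ to $\partial\KK$ exceeds any prescribed multiple of $|\tau(u)|+|\tau(u')|$. In case (a) the distance is at least a constant times $ab$, while $\tau(u)$ and $\tau(u')$ are $O(b)$. In case (b) it is at least a constant times $N$, while $\tau(u)$ and $\tau(u')$ are bounded.
\end{itemize}
Thus both $\xi=\tau(W)-a'\tau(u')$ and $\tau(W)-k\tau(u)-k\tau(u')$ lie in $\KK$. By Lemma \ref{compare}, $W$ is equivalent to the monodromy of $f$ on $A(a',b',\varepsilon)[\xi]$. Lemma \ref{bridge} completes the proof. \qed

\medskip
Corollary 1 follows by choosing $s\ge s(Z),s(Z')$.

\section{Calculations.}

\noindent{\bf The relators of Steps 1 and 2.}

Let $v,v'$ be positive words on a bordered surface with $[v]=[v']$, and let $X_v,X_{v'}$ be the corresponding fibrations over the disc. By Novikov additivity, the relator $vv'^{-1}$ has signature $\sigma(X_v)-\sigma(X_{v'})$.

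For $\lambda$ we take a lantern relator with nonseparating curves, $v$ being the three interior twists and $v'$ the four boundary twists. Then $X_v$ is a rational ball and $X_{v'}$ is the disc bundle of degree $-4$ over $S^2$. So $n=-1$, $\sigma=1$ and $\tau(\lambda)=(0,1)$.

Next take a pencil of genus $p$ in $|H|$ on a surface $R$. Let $\tilde R$ be the blow-up of the base points, and $w$ the word of Step 2. Then $X_w$ is the complement in $\tilde R$ of a neighbourhood of a fibre and two exceptional sections. This neighbourhood has signature $-1$, as does $X_{\delta\delta'}$. So $w\delta^{-1}\delta'^{-1}$ has signature $\sigma(\tilde R)+2$ and exponent sum $e(\tilde R)+4p-6$, and its type is
$$\bigl(\chi(R)+p-1,\ K_R^2-H^2+8p-6\bigr).$$
Plane cubics give $(1,2)$, with $n=10$ and $\sigma=-6$. This provides $\kappa$ and $z_1$.

For $z_2$ let $R\subset\PP^{j+2}$ be a very general complete intersection of $j$ hypersurfaces of large degree $q$, and $H$ the hyperplane class. All members of $|H|$ are irreducible, by the Noether--Lefschetz theorem. We have
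$$K_R^2=(jq-j-3)^2q^j,\qquad\sigma(R)=K_R^2-8\chi(R)=\tfrac13(j+3-jq^2)q^j,$$
while $H^2$ and $p$ are $O(q^{j+1})$. As $q\to\infty$ the slope of the type tends to $24j/(3j+1)$, which exceeds $s$ for $j$ large.

\medskip\noindent{\bf The slope of a bifibred surface.}

The canonical class of $Z(1,b)$ is numerically the pull-back of $K_Z+(2-2/b)G$, and its signature is $b\sigma(Z)$. Hence $\tau(w_b)=b\rho+O(1)$, with
$$\rho=(\rho_1,\rho_2)=\bigl(\tfrac18(D^2-\sigma(Z)),\,D^2\bigr).$$
The slope of a holomorphic Lefschetz fibration of genus $g$ is at least $4-4/g$ \cite{Xi}, so $\rho_2\ge4\rho_1$. If $\sigma(Z)<0$ then also $\rho_2<8\rho_1$. Thus $\rho_1>0$ and $4\le s(Z)<8$.

For $Y_0$ we find $D^2=10$ and $\sigma=-6$. For $Y_1$, the plane blown up at the base points of a quartic pencil, $D^2=25$ and $\sigma=-15$. Both slopes are $5$.

\medskip\noindent{\bf Proof of Corollary 2.}

The canonical bundle of $X_n$ is $\mathcal O(1,n-2,n-2)$. A general member $C$ of a covering family is not contracted by the projection to the last two factors. So $2g(C)-2\ge K\cdot C\ge n-2$. Further,
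$$\tau(X_n)=(2n^2-4n+3,\ 10n^2-32n+24).$$

Take $s=6$, and fix $g=2b-2\ge g_0$ with $b\ge64$. The pencil $u=u_{b,0}$ has $\tau(u)=(g,\,5g-6)$.

For $p+q\le15$ consider equation (\ref{eq}) with $a=5$ and $\varepsilon=0$. Require $P_i$ to vanish to order $3-i$ at $p$ points of the line $x=0$, and to order $\max(4-2i,0)$ at $q$ further points of this line. This linear system contains all multiples of $z^3$, of $x^4$, and of $\prod(y-y_j)^4$, where the $y_j$ are the chosen points. The leading forms at each of these points are arbitrary.

By Bertini's theorem, the singularities of the general member are $p$ ordinary triple points and $q$ simple elliptic points of type $z^2=\text{quartic}$. Its fibre $x=0$ is irreducible and smooth elsewhere, and its other singular fibres are irreducible and nodal.

Each singular point is resolved by an elliptic curve of square $-3$, respectively $-2$. This curve occurs with multiplicity one in the fibre, and meets the rest of it transversally in three, respectively two, points. We thus obtain a Lefschetz fibration $B(p,q)$, whose monodromy has type
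$$5\tau(u)-p\,(1,3)-q\,(1,2).$$
All these slopes lie in $(2,6]$. Let $\mathcal L$ consist of $u$ and the $B(p,q)$.

Any collection of members of $\mathcal L$ has an algebraic fibre sum. Indeed, the admissible equations are the sections of a vector bundle of rank $4(b+1)$ on the $x$-line. This bundle contains $\mathcal O(1)^{4(b+1)}$, so its sections take arbitrary values at two general points. Join the lines in a chain. A general section on the chain is then general on each line, and $H^1=0$. So the section extends to a smoothing of the chain, with the same vanishing conditions.

Resolving, we get a surface $S$ with a genus $g$ fibration, which is a fibre sum of the given members. Let $a$ be its degree in $x$, and $P,Q$ the total numbers of singular points of the two kinds. Then
$$\tau(S)+(g-1)(1,8)=a\,(g,\,5g-6)-P\,(1,3)-Q\,(1,2).$$

Put $(\chi',K')=\tau(X_n)+(g-1)(1,8)$, so that $K'=5\chi'+O(n)$. Choose $a=\lceil\chi'/(g-\frac52)\rceil$, which has the order of $n^2$. The equation $\tau(S)=\tau(X_n)$ has the integral solution
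$$P=a(3g-6)-K'+2\chi'=\tfrac32a+O(n),\qquad Q=ag-\chi'-P=a+O(n).$$
These points fit into $\lceil(P+Q)/15\rceil=a/6+O(1)$ blocks $B(p,q)$. Each block uses degree $5$, which leaves $a/6+O(1)$ full summands $u$.

For $n$ large, parts (a) and (b) of the theorem show that $X_n$ and $S$ are both diffeomorphic to $M(\tau(X_n))$. By \cite{FM}, $S$ is then minimal and of general type. \qed

\medskip\noindent{\bf Remark.} For $n>2g$, the surfaces $S$ and $X_n$ lie on no common irreducible component of the moduli space. If $j$ is the number of blocks $B(p,q)$, then $f_*\omega_{S/\PP^1}$ contains $\mathcal O(a-j)^g$, so $H^1(S,f^*T_{\PP^1})=0$. The fibration therefore extends to all small deformations of $S$. Every surface on a component through $S$ is then covered by curves with $K\cdot C\le2g-2$, and $X_n$ is not.

\end{document}
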